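\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=27mm]{geometry}

\newcommand{\mm}{\mathcal{M}^-}
\newcommand{\Lmin}{\mathcal{L}^-}
\newcommand{\Lpl}{\mathcal{L}^+}
\newcommand{\rn}{\mathbb{R}^n}
\newcommand{\ep}{\varepsilon}
\newcommand{\es}{\varepsilon_*}
\newcommand{\eh}{\varepsilon^\sharp}
\newcommand{\fin}{\hfill$\square$\medskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]

\begin{document}

\begin{center}{\bf\Large Sharp exponents in boundary weak Harnack estimates and quantitative strong maximum principles}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}\bigskip

{\small\noindent{\bf Abstract}. We prove the boundary quantitative strong maximum principle and the boundary weak Harnack inequality for non-divergence operators with unbounded drift, with explicit exponents and distance weights. For the first estimate the range of exponents is exact, in every dimension $n$ and for every ellipticity ratio $\kappa>1$; no weight is needed if $n\ge3$ and $\kappa$ is large. For the second we show that when $n\ge3$ the best exponent, both in the interior and up to the boundary, is asymptotic to $n(n-1)^n\kappa^{1-n}$, and so is not given by the fundamental solution. Our examples also complete the determination of the optimal exponent in the $W^{2,\ep}$-estimate.}

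\section{Introduction and Main Results}

This paper is about the integrability exponents in two estimates for nonnegative supersolutions of uniformly elliptic equations: the quantitative strong maximum principle (QSMP) and the weak Harnack inequality (WHI).

Let $\Omega\subset\rn$, $n\ge2$, be a bounded $C^{1,1}$-domain and $d(x)=\mathrm{dist}(x,\partial\Omega)$. We study $L^p$-viscosity solutions of
\begin{equation}\label{first}
\Lmin[u]:=\mm(D^2u)-b(x)|Du|\le f(x),\qquad u\ge0\qquad\mbox{in }\Omega,
\end{equation}
where $\mm(M)=\inf_{\lambda I\le A\le\Lambda I}\mathrm{tr}(AM)$. We write $\Lpl[u]=-\Lmin[-u]$ and
$$
\kappa=\Lambda/\lambda>1,\qquad \sigma=n(\kappa-1).
$$
The hypotheses on the data are those of Sirakov \cite{S}:
$$
0\le b\in L^q(\Omega),\qquad f\in L'(\Omega):=L^p(\Omega)\cap L^q(\{d<d_0\}),
$$
where $d_0>0$, $q>n$, $q\ge p>p_0$, and $p_0(n,\kappa)<n$ is the exponent in the maximum principle used in \cite{KS2}, \cite{S}. We set $\|g\|_{L^\ep}=(\int|g|^\ep)^{1/\ep}$ for all $\ep>0$.

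The interior WHI is due to Krylov and Safonov, and the interior QSMP to Krylov; see \cite{K}. The main result of \cite{S} extends them to the boundary: for {\it some} $\ep>0$, all solutions of \eqref{first} satisfy
\begin{align}
\inf_\Omega\frac ud&\ge c\,\|f^-\|_{L^\ep(\Omega)}-C\|f^+\|_{L'(\Omega)},\label{oldq}\\
\inf_\Omega\frac ud&\ge c\,\Big\|\frac ud\Big\|_{L^\ep(\Omega)}-C\|f^+\|_{L'(\Omega)}.\label{oldh}
\end{align}
There $\ep$ is produced by a covering argument and may depend on $b$ and $\Omega$. The problem of finding the best exponents is raised in \cite{S} as open even in the interior and for $b=0$.

Our answer involves the Krawtchouk polynomials
\begin{equation}\label{kraw}
K_j(x;\theta)=\sum_{i=0}^j\binom ji\binom xi\binom ni^{-1}(-\theta)^{-i},\qquad 0\le j\le n,\quad 0<\theta<1.
\end{equation}
For $1\le m\le n-1$ let $\theta_m=m/(m+(n-m)\kappa)$, and let $\ep_m$ be the first positive zero of $K_m(\cdot\,;\theta_m)$. We have $\ep_m<1$, since this polynomial equals $1$ at $0$ and $1-m/(n\theta_m)<0$ at $1$. Set
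$$
\es=\min_{1\le m\le n-1}\ep_m,\qquad \eh=\frac{n\es}{n-2\es}.
$$
Thus $\es=2/(\kappa+1)$ if $n=2$, while for $n=3$
$$
\es=\frac3{2\kappa+1}\quad(\kappa\le4),\qquad
\es=\frac{\kappa+10-\sqrt{\kappa^2+20\kappa+4}}{2(\kappa+2)}\quad(\kappa\ge4).
$$
As $\kappa\to\infty$ the term $i=m$ dominates the other nonconstant terms of $K_m$, which gives $\ep_m\sim m\binom nm\theta_m^m$. Hence
\begin{equation}\label{asym}
\es\sim\eh\sim n(n-1)^n\kappa^{1-n}\qquad\mbox{as }\kappa\to\infty.
\end{equation}

In the next two theorems $c,C>0$ depend on $n$, $\lambda$, $\Lambda$, $p$, $q$, $d_0$, $\|b\|_{L^q}$, $\Omega$, $\ep$ and $\beta$.

\begin{thm}\label{bqsmp} (boundary QSMP) Let $0<\ep<\es$ and $\beta>\sigma+2-1/\ep$. Then each solution of \eqref{first} satisfies
\begin{equation}\label{newq}
\inf_\Omega\frac ud\ge c\,\|d^\beta f^-\|_{L^\ep(\Omega)}-C\|f^+\|_{L'(\Omega)}.
\end{equation}
In particular, \eqref{oldq} holds for all $\ep<\min\{\es,1/(2+\sigma)\}$.
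\end{thm}

\begin{thm}\label{bwhi} (boundary WHI) Let $0<\ep<\eh$ and $\beta>\sigma+\max\{1-1/\ep,\,n-n/\ep\}$. Then each solution of \eqref{first} satisfies
\begin{equation}\label{newh}
\inf_\Omega\frac ud\ge c\,\Big\|d^\beta\,\frac ud\Big\|_{L^\ep(\Omega)}-C\|f^+\|_{L'(\Omega)}.
\end{equation}
In particular, \eqref{oldh} holds for all $\ep<\min\{\eh,1/(1+\sigma)\}$.
\end{thm}

We turn to optimality. Let $\mathcal A$ be the set of nonnegative $\phi\in C^{1,1}(\rn)$ which vanish outside $B_1$ and satisfy $\mm(D^2\phi-I)\le0$ a.e., so that $\phi-|x|^2/2$ is a supersolution.

\begin{thm}\label{sharpq} (optimality in the QSMP) For all $n\ge2$ and $\kappa>1$ there are $\phi_k\in\mathcal A$ such that $\phi_k\to0$ uniformly and
$$
\int_{B_1}|\mm(D^2\phi_k-I)|^{\es}\to\infty.
$$
\end{thm}

\begin{thm}\label{sharph} (asymptotic optimality in the WHI) Let $n\ge3$ and $\ell>n(n-1)^n$. If $\kappa$ is large enough and $\ep=\ell\kappa^{1-n}$, there are $\phi_k\in\mathcal A$ such that $\int_{B_1}\phi_k^\ep\to\infty$.
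\end{thm}

After a translation and a dilation we have $B_2\subset\Omega$. For a fixed large $C$, the functions $u_k=C+\phi_k-|x|^2/2$ then solve \eqref{first} with $b=0$ and $f=\mm(D^2u_k)\le0$, and $\inf u_k/d$ stays bounded. So {\it \eqref{newq} is false for every $\ep\ge\es$, whatever $\beta$ and $\Omega$ are}, and so is the interior QSMP. Theorem \ref{sharph} applies to the WHI in the same way. In view of \eqref{asym}, we obtain the following for the unweighted inequalities of \cite{S}.

\begin{cor}\label{cor} Let $n\ge3$.

1. If $\kappa$ is so large that $\es\le1/(2+\sigma)$ (for $n=3$, $\kappa\ge60$ suffices), then \eqref{oldq} holds if and only if $\ep<\es$.

2. The supremum of the exponents for which \eqref{oldh} holds is $(1+o(1))\,n(n-1)^n\kappa^{1-n}$ as $\kappa\to\infty$. The same is true for the interior WHI.
\end{cor}

The truncated fundamental solutions $\min\{k,|x|^{1-(n-1)\kappa}\}$ show that the WHI requires $\ep<n/((n-1)\kappa-1)$. This number equals $\eh$ if $n=2$, or if $n=3$ and $\kappa\le4$. In these cases the range of $\ep$ in Theorem \ref{bwhi} is therefore exact. By Corollary \ref{cor}, for $n\ge3$ and large $\kappa$ the fundamental solution does not even give the right order of magnitude.

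The unweighted estimates are also asymptotically sharp as $\kappa\to1$. Then $\es\to1$ (see Section \ref{prel}), so our thresholds for \eqref{oldq} and \eqref{oldh} tend to $1/2$ and $1$. Larger exponents are excluded, respectively, by $u=1-e^{-x_n/\delta}$ near a flat boundary and by $u\equiv1$. For operators in divergence form, the optimal range $\ep<1$ in \eqref{oldh} was obtained in \cite{S2}.

The closest earlier results concern the interior $W^{2,\ep}$-estimate
\begin{equation}\label{w2e}
\|\underline\Theta\|_{L^\ep(B_{1/2})}\le C\|u\|_{L^\infty(B_1)}\qquad\mbox{if }\ \mm(D^2u)\le0\mbox{ in }B_1,
\end{equation}
where $\underline\Theta(x)$ is the least opening of a concave paraboloid touching $u$ from below at $x$. Armstrong, Silvestre and Smart \cite{ASS} asked for its best exponent. Le \cite{Le} proved a lower bound polynomial in $1/\kappa$, which Mooney \cite{M} improved to $c_n\kappa^{1-n}$. Recently Nascimento and Teixeira \cite{NT} proved \eqref{w2e} below a threshold which, by \eqref{FK} below, is precisely $\es$. They showed it is optimal if $n=2$, or if $n=3$ and $\kappa\le4$; otherwise their upper bound is $n/((n-1)\kappa+1)$. Since $|\mm(D^2u)|\le n\Lambda\underline\Theta$ a.e., Theorem \ref{sharpq} closes this gap: {\it for all $n\ge2$ and $\kappa>1$, \eqref{w2e} holds if and only if $\ep<\es$}.

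Let us indicate where the ideas in the proofs come from. Integrating the area formula over all openings, and the spectral optimization in Lemma \ref{alg}, are due to \cite{NT}. We add a gradient bound on contact sets, which allows unbounded drift, and replace $\sup u$ by $\inf u$. At the boundary we superpose subsolutions, in the spirit of Landis \cite{La}, and use a version for balls of a half-space barrier of Leoni \cite{Leo}. The examples are laminates, as in \cite{MS}, \cite{F}, which we handle through a value function in the manner of Burkholder. Chen, Trudinger and Wang \cite{CTW} used stopped laminates governed by Krawtchouk polynomials, with a perturbation at the endpoint, to prove that their exponent in the ABP estimate is sharp. The proof of Theorem \ref{sharpq} is a counterpart of that construction for exponents below one. Theorem \ref{sharph} needs more, because fine oscillations make the Hessian large but not the function. There we combine lamination with a radial step and keep track of all length scales.

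Some questions remain. Apart from the cases listed above, we do not determine the exact exponent in the WHI for a fixed $\kappa$. We do not determine it in \eqref{oldq} when $\es>1/(2+\sigma)$, and we do not claim that the conditions on $\beta$ are optimal.

\section{Preliminaries}\label{prel}

From now on $\lambda=1$, $\Lambda=\kappa$ and $q<\infty$, which is no restriction. We refer to \cite{CCKS} for $L^p$-viscosity solutions. We have
$$
\Lmin[u]+\Lmin[v]\le\Lmin[u+v]\le\Lmin[u]+\Lpl[v],\qquad \Lmin[v]\le\Delta v.
$$
When a ball of radius $r$ is rescaled to $B_1$, the $L^q$-norm of the drift is multiplied by $r^{1-n/q}$.

The following known results are Theorems 2.1--2.3, 2.5 and 4.1 of \cite{S}; see also \cite{KS2}, in particular for the existence statement in (c). The constants depend on $b$ only through an upper bound for $\|b\|_{L^q}$.

\begin{thm}\label{known}
(a) If $\Lpl[w]\ge-g$ in a bounded open set $D$, $g\in L^q(D)$, and $\limsup w\le0$ at $\partial D$, then $w\le C\|g\|_{L^q(D)}$. In particular, the comparison principle holds for $\Lmin$ if one of the two functions is a strong sub- or supersolution.

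(b) If $g\in L^q(\Omega)$ and $\psi\in W^{2,q}(\Omega)$, the problem $\Lmin[v]=-g$ in $\Omega$, $v=\psi$ on $\partial\Omega$, has a unique solution, and $\|v\|_{W^{2,q}}\le C(\|g\|_{L^q}+\|\psi\|_{W^{2,q}})$.

(c) If $0\le g\in L'(\Omega)$, the problem $\Lpl[w]=-g$ in $\Omega$, $w=0$ on $\partial\Omega$, has a strong solution, and $0\le w\le C\|g\|_{L'(\Omega)}\,d$.

(d) If $\Lpl[w]\ge0$ in $B_2$, then $\sup_{B_1}w\le C_r\|w^+\|_{L^r(B_{3/2})}$ for each $r>0$.

(e) There is $\ep_0>0$ such that $\|u/d\|_{L^{\ep_0}(\Omega)}\le C\inf_\Omega u/d$ whenever $u\ge0$ and $\Lmin[u]\le0$ in $\Omega$.
\end{thm}

For bounded $g\ge0$ we denote by $G_\Omega g\ge0$ the solution in (b) with $\psi=0$. If $u\ge0$ and $\Lmin[u]\le0$ in $\Omega$, comparison in the open set $\{G_\Omega g>u\}$ shows that
\begin{equation}\label{dom}
G_\Omega g\le u\ \mbox{ on }\{g>0\}\qquad\mbox{implies}\qquad G_\Omega g\le u\ \mbox{ in }\Omega.
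\end{equation}

We will use the classical recurrence \cite[Section 9.11]{KLS}
\begin{equation}\label{rec}
xK_j=(n-j)\theta\,(K_j-K_{j+1})+j(1-\theta)(K_j-K_{j-1}),\qquad 0\le j\le n-1.
\end{equation}
For $\mu>0$ let $M_j(\mu)$ be the diagonal matrix whose first $j$ entries are $\mu$ and whose other entries are $-1$. Put $\mu_m=\kappa(n-m)/m$, so that $\theta_m=1/(1+\mu_m)$ and
\begin{equation}\label{mum}
\mm(M_m(\mu))=-m(\mu_m-\mu).
\end{equation}
For a symmetric matrix $N$ and $0<\ep<1$ define
$$
F_\ep(N)=\int_0^1\big(\det(I+zN)-1\big)z^{-\ep-1}\,dz-\frac1\ep.
$$
This is a rational function of $\ep$, which equals $\int_0^1\det(I+zN)z^{-\ep-1}dz$ for $\ep<0$. If $\theta=1/(1+\mu)$ then $\det(I+zM_j(\mu))=\sum_i\binom ji\theta^{-i}z^i(1-z)^{n-i}$. Evaluating the beta integrals, we get
\begin{equation}\label{FK}
F_\ep(M_j(\mu))=-\frac{n!}{\ep(1-\ep)\cdots(n-\ep)}\,K_j(\ep;\theta).
\end{equation}
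For $\kappa=1$ the arithmetic-geometric mean inequality gives $\ep F_\ep(M_m(\mu_m))\le-1$. By \eqref{FK} the polynomials $K_m(\cdot\,;\theta_m)$ then have no zero in $[0,1)$, and so $\es\to1$ as $\kappa\to1$.

The next lemma is essentially contained in \cite{NT}.

\begin{lem}\label{alg} If $0<\ep<\es$, there are $c,C>0$ depending on $n,\kappa,\ep$ such that
$$
F_\ep(N)\le-c+C\big(\mm(N)^+\big)^n\qquad\mbox{for all }N\ge-I.
$$
\end{lem}

\noindent{\it Proof.} The function $F_\ep$ is a polynomial of degree $n$, and $|N|\le C(1+\mm(N)^+)$ for $N\ge-I$. By compactness it suffices to show that $F_\ep(N)<0$ if $N\ge-I$ and $\mm(N)\le0$.

Let $N$ have $m$ positive eigenvalues. If $m=0$ then $F_\ep(N)\le-1/\ep$. Otherwise $m\le n-1$, the nonpositive eigenvalues have mean $-a$ with $0<a\le1$, and the positive ones have mean at most $a\mu_m$. Apply the arithmetic-geometric mean inequality to each group. It gives $\det(I+zN)\le D(az)$ on $[0,1]$, where $D(z)=(1-z)^{n-m}(1+\mu_mz)^m$. Hence
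$$
F_\ep(N)\le a^\ep\left[\int_0^a(D(z)-1)z^{-\ep-1}dz-\frac{a^{-\ep}}\ep\right].
$$
The bracket has derivative $D(a)a^{-\ep-1}\ge0$ in $a$. So it does not exceed $F_\ep(M_m(\mu_m))$, which is negative by \eqref{FK}.\fin

\section{Proof of Theorem \ref{bqsmp}}\label{secq}

We first remove $f^+$. Let $w$ be given by Theorem \ref{known}(c) with $g=f^+$. Then $\Lmin[u+w]\le-f^-$, $u+w\ge u$, and $\inf(u+w)/d\le\inf u/d+C\|f^+\|_{L'}$. By truncation of $f^-$, monotone convergence and homogeneity, in Theorems \ref{bqsmp} and \ref{bwhi} we may therefore assume
\begin{equation}\label{red}
u\ge0,\qquad\Lmin[u]\le-g,\qquad 0\le g\in L^\infty(\Omega),\qquad\inf_\Omega u/d\le1.
\end{equation}
We have to bound $\|d^\beta g\|_{L^\ep}$, respectively $\|d^{\beta-1}u\|_{L^\ep}$, by a constant.

Two ingredients are needed. The first is an interior estimate.

\begin{thm}\label{intq} Let $0<\ep<\es$. There are $\eta,C>0$ depending on $n,\kappa,q,\ep$ with the following property. If $\|b\|_{L^q(B_1)}\le\eta$, $g\ge0$ is bounded, and $u\ge0$, $\Lmin[u]\le-g$ in $B_1$, then
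$$
\|g\|_{L^\ep(B_{1/2})}\le C\inf_{B_{1/2}}u.
$$
\end{thm}

The second counts the balls near $\partial\Omega$ on which $u$ is large. Fix $\tau\in(0,1/8)$ so small that on balls of radius at most $2\tau\,\mathrm{diam}\,\Omega$ the rescaled drift is as small as the interior estimates require. For $\delta=2^{-k}\mathrm{diam}\,\Omega$, $k\ge0$, let $\{x_i\}_{i\in I_\delta}$ be a maximal $\tau\delta$-separated subset of $\Sigma_\delta=\{\delta/2<d\le\delta\}$, and put
$$
B^i=B_{\tau\delta}(x_i),\qquad m_i=\inf_{B^i}u.
$$
The balls $B^i$ cover $\Sigma_\delta$, the balls $\frac12B^i$ are disjoint, and $2B^i\subset\Omega\cap\{d\le2\delta\}$. In particular $\#I_\delta\le C\delta^{1-n}$.

\begin{lem}\label{count} Assume \eqref{red} and let $\alpha>n\kappa-1$. Then
$$
\#\{i\in I_\delta\,:\,m_i>t\}\le C\delta^{-\alpha}/t\qquad\mbox{for all }t>0.
$$
\end{lem}

\noindent{\it Proof of Theorem \ref{bqsmp}.} For any $\ep<1$ Lemma \ref{count} gives
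\begin{equation}\label{sum}
\sum_{i\in I_\delta}m_i^\ep\le C\int_0^\infty t^{\ep-1}\min\{\delta^{1-n},\delta^{-\alpha}/t\}\,dt\le C\delta^{1-n+\ep(n-1-\alpha)}.
\end{equation}
By Theorem \ref{intq} in $2B^i$ we have $\int_{B^i}g^\ep\le C\delta^{n-2\ep}m_i^\ep$. Therefore
$$
\int_{\Sigma_\delta}(d^\beta g)^\ep\le C\delta^{1+\ep(\beta-2+n-1-\alpha)}.
$$
As $\alpha\searrow n\kappa-1=n-1+\sigma$, the last exponent tends to $1+\ep(\beta-2-\sigma)>0$. We fix $\alpha$ for which it is positive and sum over $\delta$.\fin

It remains to prove Theorem \ref{intq} and Lemma \ref{count}. The former rests on the following bound.

\begin{lem}\label{core} Let $0<\ep<\es$. There are $\eta,C>0$ depending on $n,\kappa,\ep$ such that if $\|b\|_{L^n(B_1)}\le\eta$ and $v=G_{B_1}g$, then $\|g\|_{L^\ep(B_1)}\le C\sup_{\partial B_1}|Dv|$.
\end{lem}

\noindent{\it Proof.} By homogeneity we assume $|Dv|\le1$ on $\partial B_1$. For $x\in B_1$ let $\Theta(x)\in[1,\infty]$ be the least $t\ge1$ such that
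\begin{equation}\label{par}
v(z)\ge v(x)+Dv(x)\cdot(z-x)-\frac t2|z-x|^2\qquad\mbox{for all }z\in\overline{B_1}.
\end{equation}
Extend $v$ to a function in $W^{2,q}(\rn)$. By Morrey's inequality, $(\Theta-1)^q$ is bounded by a multiple of the maximal function of $|D^2v|^q$. So $\Theta$ is in weak $L^q$, and
$$
|B_1|\le J:=\int_{B_1}\Theta^\ep<\infty.
$$
Since $v$ is twice differentiable a.e., we have $D^2v\ge-\Theta I$ a.e.\smallskip

\noindent{\it Step 1. We have $|Dv|^n\le CJ\,\Theta^{n-\ep}$ in $B_1$.}

Let $R(t)\le1$ be the supremum of all $R\ge0$ such that $v\ge\frac t2(R^2-|\cdot-y|^2)$ in some ball $B_R(y)\subset B_1$. It is nonincreasing in $t$. If $\Theta(x)\le t$, the paraboloid in \eqref{par} has this form, with $y=x+Dv(x)/t$ and $R\ge|x-y|$, because $v(x)\ge0$. It is nonpositive on $\partial B_1$, so $B_R(y)\subset B_1$. Thus
\begin{equation}\label{Rt}
v\le\tfrac t2R(t)^2\quad\mbox{and}\quad|Dv|\le tR(t)\qquad\mbox{on }\{\Theta\le t\}.
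\end{equation}
Let $L>1$, $t\ge1$, and let $B_R(y)$ be admissible in the definition of $R(Lt)$, with $R>2L^{-1/2}R(t)$. In $B_{R/2}(y)$ we have $v\ge\frac38LtR^2>\frac t2R(t)^2$, hence $\Theta>t$. It follows that $|B_{R/2}|\le Jt^{-\ep}$. We have shown
$$
R(Lt)\le\max\big\{2L^{-1/2}R(t),\ C(Jt^{-\ep})^{1/n}\big\}.
$$
Since $\ep/n<1/2$, we can fix $L$ with $2L^{-1/2}\le L^{-\ep/n}$. Starting from $R(1)\le1\le CJ^{1/n}$, iteration gives $R(t)^n\le CJt^{-\ep}$ for $t\ge1$. Now use \eqref{Rt} with $t=\Theta(x)$.\smallskip

\noindent{\it Step 2. We have $J\le C$.}

Let $t>1$ and $|y|<1-1/t$. The function $v+\frac t2|\cdot-y|^2$ has positive outer normal derivative on $\partial B_1$, so it attains its minimum at some $x\in B_1$. Then $\Theta(x)\le t$ and $y=x+Dv(x)/t$. The area formula holds for continuous $W^{1,q}$-maps with $q>n$ (see \cite{MM}), so
$$
\int_{B_1}\Big(\chi_{\{\Theta\le t\}}\det(I+D^2v/t)-1\Big)\,dx\ge\big((1-1/t)^n-1\big)|B_1|\ge-\frac{n|B_1|}t.
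$$
Multiply by $t^{\ep-1}$ and integrate over $(1,\infty)$. Fubini's theorem applies, because $\ep<1$, $J<\infty$ and $D^2v\in L^n$. The substitution $t=\Theta/z$ yields
$$
\int_{B_1}\Big(\Theta^\ep F_\ep(D^2v/\Theta)+\frac1\ep\Big)\,dx\ge-\frac{n|B_1|}{1-\ep}.
$$
As $\mm(D^2v)\le b|Dv|$, Lemma \ref{alg} and Step 1 give
$$
cJ\le C+C\int_{B_1}\Theta^{\ep-n}b^n|Dv|^n\le C+C\eta^nJ.
$$
For small $\eta$ the last term can be absorbed.\smallskip

\noindent{\it Step 3. Conclusion.} We have $g=-\mm(D^2v)+b|Dv|\le n\kappa\Theta+Cb\,\Theta^{1-\ep/n}$. By H\"older's inequality, $\int g^\ep\le CJ+C\eta^\ep J^{1-\ep/n}\le C$.\fin

\noindent{\it Proof of Theorem \ref{intq}.} Let $v=G_{B_1}(g\chi_{B_{1/2}})$ and $m=\inf_{B_{1/2}}u$. Then $v\le u$, so $\|v\|_{L^{\ep_0}(B_1)}\le Cm$ by Theorem \ref{known}(e). Outside $\overline{B_{1/2}}$ we have $\Lpl[v]\ge\Lmin[v]=0$, and Theorem \ref{known}(d) gives $v\le Cm$ on $\partial B_{3/4}$.

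Let $h$ solve $\Lmin[h]=0$ in $B_1\setminus\overline{B_{3/4}}$, with $h=1$ on $\partial B_{3/4}$ and $h=0$ on $\partial B_1$. By Theorem \ref{known}(b), $\|h\|_{C^1}\le C$. Comparison gives $0\le v\le Cmh$ in this annulus. Hence $|Dv|\le Cm$ on $\partial B_1$, and Lemma \ref{core} applies.\fin

For Lemma \ref{count} we first treat a single ball.

\begin{lem}\label{one} Let $\alpha>n\kappa-1$. If $u\ge0$ and $\Lmin[u]\le0$ in $\Omega$, and $u\ge1$ in a ball $B_r(z)\subset\Omega$, then $u\ge c\,r^\alpha d$ in $\Omega$.
\end{lem}

\noindent{\it Proof. Step 1. A barrier.} Let $|z|=1$ and $\gamma=(n+1)\kappa-1$. For $x\in B_1$ put $h=1-|x|^2$, $w=x-z$ and $P=h^\kappa|w|^{-\gamma}$. With $\xi=D\log P=-2\kappa x/h-\gamma w/|w|^2$ we have
$$
\frac{D^2P}P=\xi\otimes\xi-\frac{2\kappa}hI-\frac{4\kappa}{h^2}\,x\otimes x+\frac\gamma{|w|^2}\Big(2\,\frac{w\otimes w}{|w|^2}-I\Big).
$$
Since $2x\cdot w=|w|^2-h$,
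$$
|\xi|^2=\frac{4\kappa^2|x|^2}{h^2}+\frac{2\kappa\gamma}h+\frac{\gamma(\gamma-2\kappa)}{|w|^2}.
$$
By superadditivity of $\mm$,
$$
\frac{\mm(D^2P)}P\ge\frac{2\kappa(\gamma-n\kappa)}h+\frac{\gamma\,(\gamma+1-(n+1)\kappa)}{|w|^2}=\frac{2\kappa(\kappa-1)}h\ge0.
$$
Also $h\le2|w|$, so $P\le2^\kappa|w|^{1-n\kappa}$.\smallskip

\noindent{\it Step 2. There are $R\ge2$ and $\bar r>0$ with the following property. If $Rr\le\bar r$, $|z'-z|=2Rr$, $B_{2Rr}(z')\subset\Omega$ and $u\ge1$ in $B_r(z)$, then $u\ge R^{-\alpha}$ in $B_{Rr}(z')$.}

Rescale $B_{2Rr}(z')$ to $B_1$, and set $\rho=1/(2R)$ and $\tilde P=2^{-\kappa}\rho^{n\kappa-1}P$. Then $\tilde P\le u$ at the boundary of $B_1\setminus\overline{B_\rho(z)}$. In this set $\Lpl[\tilde P-u]\ge-\tilde b|D\tilde P|$, where $\tilde b$ is the rescaled drift and $|D\tilde P|\le C_R$. By Theorem \ref{known}(a),
$$
u\ge c_1R^{1-n\kappa}-C_R\,\bar r^{\,1-n/q}\qquad\mbox{in }B_{1/2},
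$$
with $c_1=c_1(n,\kappa)>0$. We choose $R$ so that $c_1R^{1-n\kappa}\ge2R^{-\alpha}$, and then $\bar r$ small.\smallskip

\noindent{\it Step 3. Iteration.} Decrease $\bar r$ if necessary. By the uniform interior ball condition there is a unit vector $e$ such that $B_s(z+se)\subset\Omega$ for $s\le4\bar r$. Let $r_k=R^kr$, $z_0=z$ and $z_k=z_{k-1}+2r_ke$. For $k\ge1$ we have $2r_k\le|z_k-z|\le4r_k$, so $B_{2r_k}(z_k)\subset\Omega$ as long as $r_k\le\bar r$. For these $k$ Step 2 gives $u\ge(r/r_k)^\alpha$ in $B_{r_k}(z_k)$. Hence $u\ge cr^\alpha$ in a ball of radius at least $\bar r/R$, and we conclude by Theorem \ref{known}(e).\fin

\noindent{\it Proof of Lemma \ref{count}.} Let $I=\{i\in I_\delta:m_i>t\}$ and
$$
g_i=\delta^{-2}\chi_{\frac12B^i},\qquad v_i=G_\Omega g_i,\qquad v=G_\Omega\Big(\sum_{i\in I}g_i\Big).
$$
Theorem \ref{intq} in $B^i$ (with exponent $\es/2$, say) shows that $v_i\ge c$ in $\frac12B^i$. So $v_i\ge c\delta^\alpha d$ by Lemma \ref{one}. Since $\Lmin[\sum_Iv_i]\ge\sum_I\Lmin[v_i]=\Lmin[v]$, comparison gives
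\begin{equation}\label{low}
v\ge\sum_{i\in I}v_i\ge c\,(\#I)\,\delta^\alpha d.
\end{equation}

On the other hand, $-\Delta v\le\delta^{-2}\chi_{\{d\le2\delta\}}$. Let $-\Delta\psi=1$ in $\Omega$, $\psi=0$ on $\partial\Omega$. Then $\psi\le Cd$, and $|D\psi|\ge c$ near $\partial\Omega$ by the Hopf lemma. Hence
$$
-\Delta(1-e^{-\psi/\delta})=e^{-\psi/\delta}\big(\delta^{-2}|D\psi|^2+\delta^{-1}\big)\ge c\,\delta^{-2}\chi_{\{d\le2\delta\}},
$$
and so $v\le C_0$, independently of $\delta$ and $I$. By \eqref{dom} we get $tv/C_0\le u$ in $\Omega$. Together with \eqref{low} and $\inf u/d\le1$, this proves the lemma.\fin

\section{Proof of Theorem \ref{bwhi}}

The interior estimate is a consequence of Theorem \ref{intq}.

\begin{thm}\label{inth} Let $0<\ep<\eh$. There are $\eta,C>0$ depending on $n,\kappa,q,\ep$ such that if $\|b\|_{L^q(B_1)}\le\eta$ and $u\ge0$, $\Lmin[u]\le0$ in $B_1$, then $\|u\|_{L^\ep(B_{1/2})}\le C\inf_{B_{1/2}}u$.
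\end{thm}

\noindent{\it Proof.} Since $1/\eh=1/\es-2/n$, we can choose $\ep'<\es$ and $s>n/2$ with $0<1/\ep'-1/s<1/\ep$. Let $t>0$ be such that $E=\{u>t\}\cap B_{1/2}$ is not empty, and let $v=G_{B_1}\chi_E$. As $-\Delta v\le\chi_E$, we have $v\le H:=C_s|E|^{1/s}$. By \eqref{dom}, $tv/H\le u$. Theorem \ref{intq} applied to $v$ gives
$$
|E|^{1/\ep'}\le C\inf_{B_{1/2}}v\le\frac Ct\,|E|^{1/s}\inf_{B_{1/2}}u.
$$
This is a weak type bound with an exponent larger than $\ep$, and we integrate it in $t$.\fin

\noindent{\it Proof of Theorem \ref{bwhi}.} Assume \eqref{red} and keep the notation of Section \ref{secq}. By Theorem \ref{inth} in the balls $2B^i$,
$$
\int_{\Sigma_\delta}(d^{\beta-1}u)^\ep\le C\delta^{n+\ep(\beta-1)}\sum_{i\in I_\delta}m_i^\ep.
$$
If $\ep<1$, by \eqref{sum} the right-hand side is at most $C\delta^{1+\ep(\beta-1+n-1-\alpha)}$. As $\alpha\searrow n-1+\sigma$ the exponent tends to $1+\ep(\beta-1-\sigma)>0$.

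If $\ep\ge1$, we combine the bound $m_i\le C\delta^{-\alpha}$, contained in Lemma \ref{count}, with \eqref{sum} for an exponent $\ep'<1$. This gives $\sum m_i^\ep\le C\delta^{-\alpha\ep-(n-1)(1-\ep')}$. As $\alpha\searrow n-1+\sigma$ and $\ep'\nearrow1$, the total exponent of $\delta$ tends to $n+\ep(\beta-n-\sigma)>0$.

In both cases we can make the exponent positive and sum over $\delta$.\fin

\section{Proof of Theorem \ref{sharpq}}\label{secs}

We set up a construction which serves for both Theorems \ref{sharpq} and \ref{sharph}. Let $0<\ep<1$ and $\Gamma=\{M:\mm(M)<0\}$. For $M\in\Gamma$ and a bounded open set $D$, let $\mathcal A(M,D)$ be the set of nonnegative $\phi\in C^{1,1}(\rn)$ which vanish outside $D$ and satisfy $\mm(M+D^2\phi)\le0$ a.e. Thus $\mathcal A=\mathcal A(-I,B_1)$. We consider two cases:
\begin{align*}
\mbox{(Q)}\qquad&S(M,D)=\sup_{\phi\in\mathcal A(M,D)}\int_D|\mm(M+D^2\phi)|^\ep,&&\nu=0;\\
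\mbox{(H)}\qquad&S(M,D)=\sup_{\phi\in\mathcal A(M,D)}\int_D\phi^\ep,&&\nu=2\ep.
\end{align*}
In both cases $S(M,x+rD)=r^{n+\nu}S(M,D)$. The function
$$
V(M)=S(M,B_1)/|B_1|
$$
is positive, invariant under orthogonal conjugation, and homogeneous of degree $\ep$.

Suppose $\phi\in\mathcal A(M,D)$, the sets $D_i\subset D$ are open and disjoint, and $M+D^2\phi\le N_i$ a.e.\ in $D_i$, where $N_i\in\Gamma$. Then
\begin{equation}\label{glue}
S(M,D)\ge\sum_iS(N_i,D_i).
\end{equation}
Indeed, take finitely many $\phi_i\in\mathcal A(N_i,D_i)$. As $D^2\phi_i=0$ a.e.\ outside $D_i$, the function $\phi+\sum\phi_i$ belongs to $\mathcal A(M,D)$, and in $D_i$ its integrand is at least that of $\phi_i$. Taking $\phi=0$, we see that $S$ is nonincreasing in $M$ and nondecreasing in $D$.

{\it We assume from now on that $V(-I)<\infty$}, so that all values of $S$ are finite. In the next lemma $C$ depends only on $n$.

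\begin{lem}\label{split}
1. If $Q$ is a cube of side $h\le1/2$ and $M\in\Gamma$, then
$$
S(M,Q)\ge\big(1-C\nu\log(1/h)\big)\,|Q|\,V(M).
$$

2. Let $M',M''$ be diagonal matrices which differ in one entry only, by $H>0$, and let $\mm(M'),\mm(M'')\le-\eta<0$. Let $0<\delta<1/2$ and $L=\delta^{-2}(1+C\kappa H/\eta)$. Then for $M=tM'+(1-t)M''$, $0<t<1$,
$$
V(M)\ge tV(M')+(1-t)V(M'')-C\big(\delta+\nu\log(L/\delta)\big)\big(V(M')+V(M'')\big).
$$
\end{lem}

\noindent{\it Proof.} 1. Let $Q_1$ be a unit cube and $B$ its inscribed ball. Up to a null set, $Q_1\setminus\overline B$ is the disjoint union of its maximal dyadic subcubes. At most $C2^{k(n-1)}$ of them have side $2^{-k}$. Their sides $h_j$ therefore satisfy
$$
\sum h_j^{n+\nu}\ge\sum h_j^n\big(1-\nu\log(1/h_j)\big)\ge1-|B|-C\nu.
$$
By \eqref{glue}, $S(M,Q_1)\ge2^{-\nu}|B|V(M)+(1-|B|-C\nu)S(M,Q_1)$. Hence $S(M,Q_1)\ge(1-C\nu)V(M)$, and we rescale.

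2. Let the entry in question be the $i$-th. Take a $1$-periodic $g\in C^{1,1}(\mathbb R)$ with $\min g=0$, $g''=M'_{ii}-M_{ii}$ on $(0,t)$ and $g''=M''_{ii}-M_{ii}$ on $(t,1)$. Then $|g|,|g'|\le H$. Let $\zeta\in C_c^\infty(B_1)$ satisfy $0\le\zeta\le1$, $\zeta=1$ in $B_{1-\delta}$ and $|D\zeta|^2+|D^2\zeta|\le C\delta^{-2}$. Put $\phi=L^{-2}\zeta(x)g(Lx_i)\ge0$.

The matrix $M+D^2\phi$ is within $CH/(L\delta^2)$ of the segment $[M',M'']$, on which $\mm\le-\eta$ by monotonicity. So $\phi\in\mathcal A(M,B_1)$, by the choice of $L$.

The cells of the grid $L^{-1}\mathbb Z^n$ contained in $B_{1-\delta}$ have total measure at least $(1-C\delta)|B_1|$. Each cell consists of two boxes, of relative volumes $t$ and $1-t$, in which $M+D^2\phi$ equals $M'$ and $M''$ respectively. We fill these boxes with disjoint cubes of side $\delta/L$, leaving out at most a fraction $C\delta$ of the cell. Then we apply \eqref{glue} and part 1.\fin

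\noindent{\it Proof of Theorem \ref{sharpq}.} Consider case (Q) with $\ep=\es=\ep_m$. It is enough to contradict the assumption $V(-I)<\infty$. Indeed, we then have functions $\phi\in\mathcal A$ with arbitrarily large integrals. To make them uniformly small, we place copies $r^2\phi((x-y)/r)$ in disjoint balls $B_r(y)$ which fill a fixed fraction of $B_1$, with $r$ small.

Since $\nu=0$, we can let $\delta\to0$ in Lemma \ref{split}. Thus $V$ is concave in each entry on the open set of diagonal matrices in $\Gamma$. In particular it is continuous there \cite[Theorem 2.31]{D}.

Let $0<\mu<\mu_m$, $\theta=1/(1+\mu)$, $M_j=M_j(\mu)$ and $V_j=V(M_j)$, $0\le j\le m$. These matrices lie in $\Gamma$, by \eqref{mum}. Fix $j\le m-1$ and a small $s>0$. We pass from $M_j$ to $(1+s)M_j$ by changing one entry at a time. Writing $V[\,\cdot\,]$ for $V$ as a function of the entry being changed, concavity gives
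\begin{align*}
V[(1+s)\mu]-V[\mu]&\le s(1-\theta)\big(V[\mu]-V[-1]\big),\\
V[-1-s]-V[-1]&\le s\theta\,\big(V[-1]-V[\mu]\big).
\end{align*}
As $s\to0$, all matrices which occur here tend to permutations of $M_j$ or $M_{j\pm1}$, so they belong to $\Gamma$. Add the $n$ inequalities, divide by $s$ and let $s\to0$. By homogeneity and continuity,
\begin{equation}\label{super}
\ep V_j\le(n-j)\theta\,(V_j-V_{j+1})+j(1-\theta)(V_j-V_{j-1}),\qquad0\le j\le m-1.
\end{equation}

We compare with $K_j=K_j(\ep;\theta)$, for which equality holds by \eqref{rec}. Write \eqref{super} as
$$
(n-j)\theta\,\frac{V_{j+1}}{V_j}\le(n-j)\theta-\ep+j(1-\theta)\Big(1-\frac{V_{j-1}}{V_j}\Big),
$$
where the last term is absent for $j=0$. Starting from $K_0=1$, induction gives $K_{j+1}/K_j\ge V_{j+1}/V_j>0$ for $j\le m-1$. Hence $V_m\le K_m(\ep;\theta)V(-I)$.

Testing with $\phi=0$ gives $V_m\ge(m(\mu_m-\mu))^\ep$. Also $K_m(\ep;\theta_m)=0$, and $K_m$ is smooth in $\theta$. So for $\mu$ close to $\mu_m$,
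$$
(\mu_m-\mu)^\ep\le C(\mu_m-\mu)\,V(-I).
$$
Since $\ep<1$, this is impossible as $\mu\nearrow\mu_m$.\fin

\section{Proof of Theorem \ref{sharph}}

We use case (H) of Section \ref{secs}. Let $n\ge3$, $\ell>0$ and $\ep=\ell\kappa^{1-n}$, and suppose that $V(-I)<\infty$ along a sequence $\kappa\to\infty$. We must show that $\ell\le n(n-1)^n$.

Fix $s\in(0,1/2)$. The symbols $o$ and $O$ refer to $\kappa\to\infty$ with $n,\ell,s$ fixed. Set
$$
a=\frac1{1-s},\qquad\mu=\frac{\kappa-1}{a(n-1)},\qquad\theta=\frac1{1+\mu}\sim\frac{a(n-1)}\kappa,\qquad\omega=\kappa^{1-n}\log\kappa.
$$
The losses caused by changes of scale will be $O(\omega)$, and it is essential that $\omega=o(\theta^{n-2})$. For $0\le j\le n-2$ let $M_j=M_j(\mu)$, $V_j=V(M_j)$ and $w_j=1-V_j/V_0\in[0,1]$. Put $w_{n-1}=w_n=1$.\smallskip

\noindent{\it Step 1. We have $w_1\le(A_1(s)+o(1))\,\theta^{n-2}$, where $A_1(s)\to n-1$ as $s\to0$.}

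Consider the diagonal matrices with entries in $\{-a,-1,\mu,a\mu\}$ and at least one negative entry. They satisfy $\mm\le(n-1)a\mu-\kappa=-1$ and $V\le V(-aI)\le2V_0$. For such matrices Lemma \ref{split}.2, with $\eta=1$, $H=O(\kappa)$ and $\delta=\kappa^{1-n}$, has an error term $O(\omega)V_0$.

Let $1\le j\le n-2$. Starting from $M_j$, split each entry once, by means of
$$
\mu=\big(1-s(1-\theta)\big)\,a\mu+s(1-\theta)(-a),\qquad-1=s\theta\,a\mu+(1-s\theta)(-a).
$$
We treat the positive entries first, and discard a branch as soon as it has $n-1$ positive entries. Then all matrices used are of the above type. While the negative entries are being split the number of positive entries cannot decrease. So no branch which would end with at most $n-2$ positive entries is discarded.

Let $P_{ji}$ be the probability of $i$ successes in $n$ independent trials, of which $j$ have success probability $1-s(1-\theta)$ and $n-j$ have success probability $s\theta$. Since $V(aM_i)\ge V_i$, we obtain $V_j\ge\sum_{i\le n-2}P_{ji}V_i-O(\omega)V_0$, that is,
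\begin{equation}\label{chain}
w_j\le\sum_{i=1}^nP_{ji}w_i+O(\omega).
\end{equation}
Put $W_j=w_j/\theta^{n-1-j}$ for $1\le j\le n-1$, and $W=\max_jW_j\ge W_{n-1}=1$. We have $\theta^{j-i}P_{ji}\to0$ if $i<j$, and
$$
\theta^{j-i}P_{ji}\to(1-s)^j\binom{n-j}{i-j}s^{i-j}\qquad\mbox{if }i\ge j.
$$
Divide \eqref{chain} by $\theta^{n-1-j}$. The term $i=n$ and the error term become $o(1)$, and we get
$$
\big(1-(1-s)^j\big)W_j\le\sum_{i=j+1}^{n-1}\binom{n-j}{i-j}s^{i-j}W_i+o(1)W,\qquad1\le j\le n-2.
$$
Let $A_j(s)$ solve the corresponding triangular system of equalities, without the last term and with $A_{n-1}=1$. Downward induction gives $W_j\le A_j(s)+o(1)W$. Hence $W$ is bounded and $W_1\le A_1(s)+o(1)$.

As $s\to0$ the $A_j(s)$ converge, again by downward induction, to numbers satisfying $jA_j=(n-j)A_{j+1}$. So $A_1(s)\to\prod_{j=1}^{n-2}\frac{n-j}j=n-1$.\smallskip

\noindent{\it Step 2. With $\rho=e^{-\theta}$, we have}
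\begin{equation}\label{radial}
V_0\ge\rho^{n+2\ep}e^{(1-s)\ep}\,V_0+(1-\rho^n)\big(1-O(\omega)\big)V_1.
\end{equation}

Let $\gamma=(1-s)(1+\mu)$, so that $\rho^{-\gamma}=e^{1-s}$. Define a radial function $U\in C^{1,1}$ by $U=-|x|^2/2$ outside $B_1$ and
$$
U'(r)=-r^{1-\gamma}\quad(\rho\le r\le1),\qquad U'(r)=-e^{1-s}r\quad(r\le\rho).
$$
In $B_\rho$ we have $D^2U=-e^{1-s}I$. In the annulus $\rho<|x|<1$,
$$
D^2U=|x|^{-\gamma}(\gamma\,\hat x\otimes\hat x-I),\qquad\hat x=x/|x|,\qquad1\le|x|^{-\gamma}\le e.
$$
This matrix is in $\Gamma$, because $\gamma-1<(n-1)\kappa$. Moreover $U'(r)+r\le0$, so $U+|x|^2/2\ge0$. Thus $U+|x|^2/2\in\mathcal A$.

The annulus has width comparable to $1/\kappa$. Hence the cubes of the grid $\kappa^{-n}\mathbb Z^n$ which it contains fill it up to a fraction $O(\kappa^{1-n})$. In the annulus $|D^3U|=O(\kappa^2)$, so the oscillation of $D^2U$ in each of these cubes is $O(\kappa^{2-n})$, which is less than $s$ for large $\kappa$. Therefore in the cube with center $y$,
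$$
D^2U\le|y|^{-\gamma}(\gamma\,\hat y\otimes\hat y-I+sI)=(1-s)|y|^{-\gamma}\big((1+\mu)\,\hat y\otimes\hat y-I\big).
$$
The last matrix is conjugate to $(1-s)|y|^{-\gamma}M_1$, and the value of $V$ at it is at least $2^{-\ep}V_1$. We apply \eqref{glue} to $B_\rho$ and these cubes. Together with Lemma \ref{split}.1, this gives \eqref{radial}.\smallskip

\noindent{\it Step 3. Conclusion.} We have $\rho^{2\ep}e^{(1-s)\ep}\ge1+\ep(1-s-2\theta)$ and $1-\rho^n\le n\theta$. Dividing \eqref{radial} by $V_0$ and using Step 1, we find
$$
\rho^n\ep\,(1-s-2\theta)\le n\theta\big(w_1+O(\omega)\big)\le n\big(A_1(s)+o(1)\big)\theta^{n-1}.
$$
Multiply by $\kappa^{n-1}$ and let $\kappa\to\infty$. This gives $\ell\le n(n-1)^{n-1}(1-s)^{-n}A_1(s)$. Letting $s\to0$, we obtain $\ell\le n(n-1)^n$.\fin

\end{document}
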